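\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\III}{{\mathcal I}}
\newcommand{\GGG}{{\mathcal G}}
\newcommand{\LLL}{{\mathcal L}}
\newcommand{\MMM}{{\mathcal M}}
\newcommand{\NNN}{{\mathcal N}}
\newcommand{\TTT}{{\mathcal T}}
\newcommand{\YYY}{{\mathcal Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
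\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lra}{\longrightarrow}

\title[An integrable system attached to a cubic surface]
{An integrable system and a flat connection attached to a cubic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth cubic surface $S$ determines six planes in the space $\PP^5$ of
plane conics. The algebra of symmetric tensors on the blowup $Y$ of these
planes is shown to be a polynomial ring with generators of degrees
$2,2,2,2,3$. They define a Lagrangian fibration on $T^*Y$ whose general
fiber is, up to codimension $2$, the intermediate Jacobian of a cubic
threefold containing $S$. This integrable system is not isotrivial and is
not a Hitchin system. It yields flat projective connections, over the space
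of six points of the plane, on the spaces of sections of line bundles on $Y$.
\end{abstract}
\maketitle

\section*{Introduction}

Hitchin discovered in \cite{H1} that the cotangent bundle of the moduli space
of stable bundles on a curve is an algebraically completely integrable system.
The symmetric tensors on the moduli space form a Poisson commutative polynomial
ring, and their general level set is an abelian variety minus a subset of
codimension at least $2$. In \cite{H2} he used the quadratic tensors to
construct a flat projective connection on the spaces of generalized theta
functions.

It is natural to ask which other projective manifolds have such a cotangent
bundle. Apart from isotrivial cases, such as abelian varieties, all the examples
we know of come from Higgs bundles on curves. Kim--Lee \cite{KL} proposed to look
for further ones and treated the quartic del Pezzo surface.
Beauville, Etesse, H\"oring, Liu and Voisin \cite{BEHLV} extended this to
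intersections of two quadrics of any dimension, and pointed out how exceptional
the phenomenon is. Then Benedetti--H\"oring--Liu \cite{BHL} showed that these
systems are again Hitchin systems, for twisted Spin bundles. This leaves the
question whether every non-isotrivial example is a Hitchin system. There is a
parallel question for the connection, which has been constructed for abelian
varieties \cite{W} and for moduli of bundles on curves, possibly with parabolic
structure \cite{H2}, \cite{vGdJ}, \cite{BBMP}, \cite{BMW}.

We answer the first question in the negative, by an example in which a cubic
surface takes the place of the curve. Let $S=\{f=0\}\subset\PP^3$ be the blowup
of six points $p_1,\dots,p_6\in\PP^2$. The conics of the dual plane containing
the line $p_i^\vee$ form a plane $\Pi_i\subset\PP^5$. Let $Y$ be obtained from
$\PP^5$ by blowing up $\Pi_1,\dots,\Pi_6$ successively. We prove that
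$$
\bigoplus_{m\ge0}H^0(Y,S^mT_Y)=\CC[\ell_0,\ell_1,\ell_2,\ell_3,c],\qquad
\deg\ell_i=2,\quad\deg c=3,
$$
that these tensors Poisson commute, and that their general level set in $T^*Y$
is, up to codimension $2$, the intermediate Jacobian of the cubic threefold
$$
f(x)+t^2(\ell_0x_0+\dots+\ell_3x_3)+c\,t^3=0
$$
(Theorem \ref{main}). This holds for every smooth $S$. The system determines
$S$, and it is not a Hitchin system for any curve and any reductive group, in the
broad sense of Definition \ref{deftype} (Theorem \ref{nothitchin}).

The same example gives a Hitchin connection outside the two classical settings.
The forms of degree $d$ on $\PP^5$ with multiplicity at least $m_i$ along $\Pi_i$,
if nonzero ones exist for general $p_i$, form a vector bundle with a flat
projective connection over the space of six points in general position
(Theorem \ref{connection}).

The link between $Y$ and cubic threefolds is the moduli space $M_X$ of stable
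rank $2$ bundles with $c_1=0$, $c_2=2$ on a cubic threefold $X$. By the work of
Markushevich--Tikhomirov \cite{MT1}, Iliev--Markushevich \cite{IM} and Druel
\cite{Dr}, it is an open subset of the intermediate Jacobian; we use the
account in \cite{B2}. The device of assembling the $M_X$ over a five-parameter
family into a symplectic tenfold is due to Markushevich--Tikhomirov \cite{MT2},
for the hyperplane sections of a cubic fourfold considered by Donagi--Markman
\cite{DM}. Beauville \cite{B2} applied it to the cubics through a K3 surface.
The new point here is that for the above family the tenfold is, up to
codimension $2$, open in a cotangent bundle. A bundle on $X$ gives a point of $Y$
by restriction to $S$, and its first derivative in the normal direction gives a
covector at this point. The affine threefolds $f+\ell+c=0$ also occur in physics,
as a Seiberg--Witten geometry; see \cite{DVX}.

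The paper is organized as follows.

In Section 1, we identify $Y$, in codimension $1$, with a moduli space of rank
$2$ sheaves on $S$.

In Section 2, we describe the cotangent vectors at a stable bundle by
skew-symmetric $6\times6$ matrices. The five tensors appear as coefficients of a
Pfaffian.

In Section 3, we extend the tensors to the whole of $Y$, find their general level
set and determine the algebra of symmetric tensors.

In Section 4, we compute the discriminant of the system. Its conormal directions
distinguish it from the discriminant of a Hitchin system.

In Section 5, we compute $H^1(Y,T_Y)$ and construct the connection.

We work over $\CC$.

\section{Sheaves on the cubic surface}

Let $S\subset\PP^3$ be a smooth cubic surface with equation $f=0$, so that
$\omega_S=\OOO_S(-1)$. Degrees and slope stability refer to $\OOO_S(1)$. Fix a
blowdown $\pi:S\to\PP^2$ of six lines $e_i$ to points $p_i$, and put
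$\eta=\pi^*\OOO(1)$, $W=H^0(S,\eta)$. Let $\PP^5$ be the space of conics in the
plane $|\eta|$, and $\Pi_i\subset\PP^5$ the plane of conics containing the pencil
$p_i^\vee$ of lines through $p_i$. Two of these planes meet in one point, and no
three have a common point. We denote by $Y$ the smooth projective fivefold
obtained by blowing up $\Pi_1$, then the strict transform of $\Pi_2$, and so on
up to $\Pi_6$.

A \emph{root} is a line bundle $L$ on $S$ with $\deg L=0$ and $L\cdot L=-2$.
There are $72$ roots. By Riemann--Roch, a root has no cohomology, and
$h^1(L^{\otimes2})=3$. We call a rank $2$ vector bundle $E$ on $S$
\emph{Pfaffian} if $c_1(E)=0$, $c_2(E)=2$ and $H^0(E)=0$.

\begin{lemma}\label{stab}
Let $E$ be a Pfaffian bundle.

(i) $H^i(E)=H^i(E(-1))=0$ for all $i$.

(ii) $E$ is semistable. It fails to be stable exactly when it is an extension of
$L^{-1}$ by $L$ for a root $L$. The nonsplit extensions are simple and depend on
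$2$ parameters.

(iii) If $E$ is stable, then $L\cdot\eta\le0$ for every invertible subsheaf
$L\subset E$, and $E$ is trivial on a general curve of $|\eta|$.
\end{lemma}

\begin{proof}
(i) We have $\chi(E)=0$ and $H^2(E)=H^0(E(-1))^*=0$. So $E$ has no cohomology,
and neither has $E(-1)$, by Serre duality.

(ii) Let $L\subset E$ be a saturated invertible subsheaf, with quotient
$\III_Z\otimes L^{-1}$. Then $L\cdot L=\operatorname{length}Z-2\ge-2$, and
$H^0(L)=0$. If $\deg L\ge0$, then also $H^2(L)=0$, so that
$$
0\ge\chi(L)=1+\tfrac12(L\cdot L+\deg L).
$$
Hence $L$ is a root and $Z=\varnothing$. The remaining assertions follow from
$h^0(L^{\otimes\pm2})=0$ and $h^1(L^{\otimes2})=3$.

(iii) We may assume $L$ saturated. By stability $\deg L<0$, so $H^2(L^{-1})=0$
and $\chi(L^{-1})=1+\frac12(L\cdot L-\deg L)>0$. Thus $L^{-1}$ is effective, and
$L\cdot\eta\le0$. It follows that $(\pi_*E)^{\vee\vee}$ is semistable on $\PP^2$.
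It is trivial on a general line by the Grauert--M\"ulich theorem.
\end{proof}

We recall the corresponding sheaves on the plane (see \cite{Ba} and
\cite[Ch.~II]{OSS}). Let $\MMM_0$ be the set of sheaves $E_0$ on $\PP^2$ that are
either stable rank $2$ bundles with $c_1=0$, $c_2=2$, or nonsplit extensions of
$\III_q$ by $\III_p$ with $p\ne q$. Beilinson's theorem gives a resolution
$$
0\lra\OOO(-1)^2\lra\Omega^1(1)^2\lra E_0\lra0,
$$
whose matrix is the multiplication map
$$
K:W\lra\Hom\bigl(H^1(E_0(-2)),H^1(E_0(-1))\bigr)=\Mat_2 .
$$
This identifies $\MMM_0$, compatibly with families, with the space of injective
linear maps $K:W\to\Mat_2$ modulo $GL_2\times GL_2$. The stable bundles
correspond bijectively to the smooth conics $\det K=0$. The extensions correspond
to triangular matrices with three independent entries, and their conic is
$p^\vee\cup q^\vee$. The entries of $K$ span $W^*$, so the map $K\mapsto\det K$ is
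a submersion. Therefore $\MMM_0$ is a smooth $5$-dimensional open subset of the
moduli space of simple sheaves, and $\det:\MMM_0\to\PP^5$ is \'etale, with image
the conics of rank at least $2$.

Here and below, moduli spaces of simple sheaves are algebraic spaces, possibly
nonseparated, with universal families locally in the \'etale topology \cite{AK}.

On $S$, let $\MMM^s$ be the set of stable Pfaffian bundles. Let $\MMM^\partial$
be the set of nonsplit extensions
$$
0\lra\III_p\lra E\lra\III_q\lra0,\qquad p\ne q,\quad
p,q\in S\setminus\textstyle\bigcup e_i .
$$
There is one such sheaf for each pair $(p,q)$, and it is the pullback of a sheaf
from $\MMM_0$. Put $\MMM=\MMM^s\cup\MMM^\partial$.

\begin{lemma}\label{open}
$\MMM$ is a smooth open subset, of dimension $5$, of the moduli space of simple
sheaves on $S$, and $T^*_E\MMM=\Ext^1(E,E(-1))$. The determinant of the
multiplication map
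$$
K:W\lra\Hom\bigl(H^1(E(-2\eta)),H^1(E(-\eta))\bigr)
$$
defines a morphism $\rho:\MMM\to\PP^5$.
\end{lemma}

\begin{proof}
Clearly $\MMM^s$ is open. A small deformation of $E\in\MMM^\partial$ has the form
$\pi^*E_0$, where $E_0\in\MMM_0$ is locally free at the $p_i$. If $E_0$ is not a
bundle, then $\pi^*E_0\in\MMM^\partial$. Otherwise $\pi^*E_0$ is Pfaffian. It is
then stable by Lemma \ref{stab} and semicontinuity, because $\Hom(L,E)=0$ for all
roots $L$. So $\MMM$ is open. For $E\in\MMM$ we have
$\Ext^2(E,E)=\Hom(E,E(-1))^*=0$ and $\chi(E,E)=-4$. This gives the smoothness and
the dimension, and the cotangent space is given by Serre duality.

For $k=1,2$ we have $\chi(E(-k\eta))=-2$ and $H^0(E(-k\eta))=0$. The group
$H^2(E(-k\eta))$ is dual to $\Hom(E,\omega_S(k\eta))$. Since
$\omega_S(k\eta)\cdot\eta<0$, this vanishes for $E\in\MMM^s$ by Lemma
\ref{stab} (iii), and for $E\in\MMM^\partial$ by the defining extension. So $K$ is
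a $2\times2$ matrix. Its kernel at a curve $C\in|\eta|$ is $H^0(E(-\eta)|_C)$,
which is zero for general $C$. Hence $\det K\ne0$.
\end{proof}

Let $D_i\subset\MMM^s$ be the locus of bundles that are not trivial on $e_i$. It
is closed in $\MMM$. For a smooth rational curve $C\subset S$, let $\lambda_C$ be
the line bundle on $\MMM^s$ with fiber
$\det R\Gamma(E|_C\otimes\OOO_{\PP^1}(-1))^{-1}$. Then $D_i$ is the zero scheme of
the canonical section of $\lambda_{e_i}$, and $\rho^*\OOO(1)=\lambda_C$ for smooth
$C\in|\eta|$.

\begin{lemma}\label{jump}
(i) The $D_i$ are nonempty reduced divisors without common components, and
$\rho(D_i)\subset\Pi_i$.

(ii) Pullback by $\pi$ identifies $\MMM\setminus\bigcup D_i$ with an open subset
of $\MMM_0$ whose complement has dimension at most $2$. In particular, $\MMM$ is
irreducible and $\rho$ is birational.
\end{lemma}

\begin{proof}
(i) Let $E\in\MMM^s$ and $i\ne j$. The line bundle $\omega_S(e_i+e_j)$ has degree
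$-1$, so $H^2(\mathcal End(E)(-e_i-e_j))=0$ by duality and stability. Hence the
deformations of $E$ induce a versal deformation of $E|_{e_i\sqcup e_j}$. In a
versal family of rank $2$ bundles of degree $0$ on $\PP^1$, the nontrivial ones
form a reduced divisor. So the $D_i$ are reduced divisors without common
components.

To see that $D_i\ne\varnothing$, take the root $L=\OOO(e_j-e_i)$ and a nonsplit
extension of $L^{-1}$ by $L$. Its restriction to $e_i$ is
$\OOO(1)\oplus\OOO(-1)$. In its $5$-dimensional deformation space, the bundles
that are nontrivial on $e_i$ form a subset of dimension at least $4$, and the
nonstable ones a subset of dimension at most $2$.

If $C\in|\eta|$ contains $e_i$, then $E|_{e_i}\otimes\OOO_{\PP^1}(-1)$ is a
subsheaf of $E(-\eta)|_C$. For $E\in D_i$ it has a section, so $\det K$ vanishes
at $C$. Thus $\rho(D_i)\subset\Pi_i$.

(ii) A sheaf that is locally free near $e_i$ and trivial on $e_i$ descends to a
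sheaf locally free at $p_i$. A Pfaffian bundle descends in this way to a stable
one. The sheaves of $\MMM_0$ which are not obtained are those singular at some
$p_i$ and the bundles with nonstable pullback. Both sets have dimension at most
$2$.
\end{proof}

\begin{proposition}\label{model}
There are an open subset $\MMM'\subset\MMM$ containing $\MMM^\partial$ and an
\'etale birational lift $\rho':\MMM'\to Y$ of $\rho$, such that
$\MMM\setminus\MMM'$ and $Y\setminus\rho'(\MMM')$ have codimension at least $2$.
Consequently, $T^*\MMM$ and $T^*Y$ have the same regular functions.
\end{proposition}

\begin{proof}
By Lemma \ref{jump}, $\rho$ is \'etale outside $\bigcup D_i$, and the image of
this open set is $\PP^5\setminus\bigcup\Pi_i$ minus a subset of dimension at most
$2$. It remains to study $\rho$ at the general points of the $D_i$.

Work on the smooth quasi-projective variety $\MMM^s$. The endomorphism bundle of
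the local universal families is defined globally on $S\times\MMM^s$. Let $\delta$
be its second Chern class, and $\pr$ the projection to $\MMM^s$. The
Grothendieck--Riemann--Roch theorem gives, in $\Pic(\MMM^s)\otimes\QQ$,
$$
\lambda_C=\tfrac14\pr_*(\delta\cdot C),\qquad
K_{\MMM^s}=\tfrac12\pr_*(\delta\cdot K_S).
$$
As $K_S=-3\eta+\sum e_i$, we obtain $K_{\MMM^s}=\rho^*K_{\PP^5}+2\sum D_i$. Let
$R$ be the ramification divisor of $\rho$. Then a multiple of $R-2\sum D_i$ is the
divisor of a function invertible on $\MMM^s\setminus\bigcup D_i$. This function
extends to a unit on the space of smooth conics. It is constant, because the
discriminant of conics is irreducible. Hence $R=2\sum D_i$.

Let $D$ be a component of $D_i$. Near a general point of $D$, the ideal of $\Pi_i$
pulls back to $\OOO(-mD)$ with $m\ge1$, so $\rho$ lifts to the blowup of $\PP^5$
along $\Pi_i$. Let $a\ge0$ be the multiplicity of $D$ in the ramification divisor
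of the lift. Since $\Pi_i$ has codimension $3$, we have $2=a+2m$. So $a=0$: the
lift is \'etale at the general point of $D$, and $D$ dominates the exceptional
divisor. Over the general point of $\Pi_i$, this blowup coincides with $Y$. All
the $D_i$ are nonempty, so all six exceptional divisors of $Y$ are reached.
\end{proof}

\section{Covectors and Pfaffian cubic threefolds}

Let $\BB=\BB_2\oplus\BB_3$, where $\BB_2=H^0(\PP^3,\OOO(1))$ and $\BB_3=\CC$. We
let $\CC^*$ act on $\BB_k$ with weight $k$. For $b=(\ell,c)\in\BB$, put
$$
f_b(x,t)=f(x)+t^2\ell(x)+t^3c,\qquad X_b=\{f_b=0\}\subset\PP^4 .
$$
Let $U\subset\BB$ be the open set where $X_b$ is smooth. It contains $(0,1)$.

Each $X_b$ has $S$ as its hyperplane section $t=0$. Moreover, the first
infinitesimal neighborhood $S_2=\{f=t^2=0\}$ does not depend on $b$, and
forgetting $t$ defines a retraction $r:S_2\to S$. Let $\GGG$ be a coherent sheaf
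on $X_b$ on which $t$ is not a zero divisor, and $E=\GGG|_S$. We denote by
$$
\varphi(\GGG)\in\Ext^1_S(E,E(-1))
$$
the class of the extension
\begin{equation}\label{phi}
0\lra E(-1)\stackrel{t}{\lra}r_*(\GGG|_{S_2})\lra E\lra0 .
\end{equation}
If $E\in\MMM$, this is a cotangent vector to $\MMM$. In a flat family of such
sheaves $\GGG$, all the terms of (\ref{phi}) are flat over the base, so the
construction is compatible with families.

Let $E$ be Pfaffian. By Lemma \ref{stab} (i), $E(1)$ is an Ulrich bundle of rank
$2$ with determinant $\OOO_S(2)$. By \cite[Sect.~2]{B1}, it follows that $E$ has a
resolution
\begin{equation}\label{res}
0\lra\OOO_{\PP^3}(-2)^6\stackrel{A}{\lra}\OOO_{\PP^3}(-1)^6\lra E\lra0,
\end{equation}
where $A$ is skew-symmetric and $\Pf A=f$. Conversely, every such $A$ defines a
Pfaffian bundle. The skew pairing on $E$ is unique up to a scalar, so $E$
determines $A$ up to $A\mapsto gAg^t$ with $g\in SL_6$.

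Let $V_A$ be the space of constant skew-symmetric $6\times6$ matrices $B$ such that
the coefficient of $t$ in $\Pf(A+tB)$ is zero. This coefficient is a quadratic form
in $x$ depending linearly on $B$. Hence $V_A$ is a vector space of dimension at
least $15-10=5$. For $B\in V_A$ we have $\Pf(A+tB)=f_b$ for a unique $b\in\BB$, and
$$
\GGG_{A,B}=\coker\bigl(A+tB:\OOO_{\PP^4}(-2)^6\lra\OOO_{\PP^4}(-1)^6\bigr)
$$
is a sheaf on $X_b$ restricting to $E$. As $A$ is injective, $t$ is not a zero
divisor on it.

\begin{lemma}\label{cov}
The map $V_A\to\Ext^1_S(E,E(-1))$, $B\mapsto\varphi(\GGG_{A,B})$, is linear and
injective. It is bijective if $E$ is simple.
\end{lemma}

\begin{proof}
The natural map $\Ext^1_S(E,E(-1))\to\Ext^1_{\PP^3}(E,E(-1))$ is injective, since
an $\OOO_{\PP^3}$-linear splitting is $\OOO_S$-linear. By (\ref{res}) and the
vanishing of $H^0(E)$ and $H^1(E)$,
\begin{equation}\label{mat}
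\Ext^1_{\PP^3}(E,E(-1))=\Hom(\OOO(-2)^6,E(-1))=\Mat_6(\CC).
\end{equation}
As a sheaf on $\PP^3$, the middle term of (\ref{phi}) for $\GGG_{A,B}$ is the
cokernel of
$$
\begin{pmatrix}A&0\\ B&A\end{pmatrix}:
\OOO(-2)^6\oplus\OOO(-3)^6\lra\OOO(-1)^6\oplus\OOO(-2)^6 .
$$
So the image of $\varphi(\GGG_{A,B})$ in (\ref{mat}) is $B$, once the sign of the
identification is suitably chosen. This proves linearity and injectivity.
Finally, $E$ is semistable, so $\Ext^2(E,E)=0$ and
\begin{equation}\label{dimext}
\dim\Ext^1_S(E,E(-1))=\dim\Ext^1_S(E,E)=4+\dim\End(E).
\end{equation}
This is $5$ when $E$ is simple.
\end{proof}

\begin{proposition}\label{hdef}
There is a morphism $h:T^*\MMM^s\to\BB$ such that
$$
h\bigl(E,\varphi(\GGG_{A,B})\bigr)=b\qquad\text{whenever}\qquad\Pf(A+tB)=f_b .
$$
Its components $\ell$ and $c$ are homogeneous of degrees $2$ and $3$ on the
cotangent spaces. The point $(E,\varphi(\GGG_{A,B}))$ determines the sheaf
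$\GGG_{A,B}$ up to isomorphism.
\end{proposition}

\begin{proof}
Let $(E,\varphi)\in T^*\MMM^s$. Choose any linear resolution (\ref{res}), with a
matrix $A'$ which need not be skew, and let $B'$ be the matrix of $\varphi$ in
(\ref{mat}). A change of resolution multiplies $A'+tB'$ on both sides by
invertible constant matrices. So the cokernel of $A'+tB'$ depends only on
$(E,\varphi)$. By Lemma \ref{cov}, it is $\GGG_{A,B}$ for some $B\in V_A$, and
$$
f_b^2=f^2\,\det(A'+tB')/\det A' .
$$
The coefficients of $t^2$ and $t^3$ in $f_b^2$ are $2f\ell$ and $2fc$, so this
identity determines $b$. The linear resolution exists locally in families, hence
$b$ depends regularly on $(E,\varphi)$. Multiplying $\varphi$ by a scalar amounts
to rescaling $t$, which gives the degrees.
\end{proof}

\begin{lemma}\label{bad}
(i) The pairs $(A,B)$ with $\Pf A=f$, $B\in V_A$ and $\coker A$ nonstable form a
set of dimension at most $42$.

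(ii) The complement of $h(T^*\MMM^s)$ in $\BB$ has codimension at least $2$.
\end{lemma}

\begin{proof}
(i) Use Lemma \ref{stab} (ii), Lemma \ref{cov} and (\ref{dimext}). The nonsplit
extensions contribute at most $2+35+5$ dimensions, and the split ones at most
$35+6$.

(ii) Every cubic form in five variables is the Pfaffian of a skew $6\times6$ matrix
of linear forms; see \cite{B1} for smooth cubics and \cite{Co} for singular ones.
So the fibers of $\Pf:\CC^{75}\to\CC^{35}$ over the $f_b$ are nonempty, of dimension
at least $40$. If a $4$-dimensional subset of $\BB$ were missed by $h$, the set in
(i) would have dimension at least $44$.
\end{proof}

\section{Lagrangian fibration on $T^*Y$}

Let $X$ be a smooth cubic threefold, $F$ its Fano surface of lines, and $J$ the
translate of its intermediate Jacobian that parametrizes $1$-cycles of degree $2$.
Let $M_X$ be the moduli space of stable rank $2$ bundles on $X$ with $c_1=0$,
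$c_2=2$. We use the following results of \cite{MT1}, \cite{IM} and \cite{Dr}; see
\cite{B1} and \cite[Sects.~1, 2, 6]{B2}.

\begin{theorem}\label{known}
(i) The bundles $\GGG\in M_X$ are exactly the cokernels of the skew matrices
$\OOO_{\PP^4}(-2)^6\to\OOO_{\PP^4}(-1)^6$ whose Pfaffian is an equation of $X$.
They satisfy $\Ext^2(\GGG,\GGG)=0$.

(ii) The second Chern class defines an isomorphism of $M_X$ onto the complement in
$J$ of the ample divisor $F+F$.

(iii) A Gieseker semistable sheaf of rank $2$ with Chern classes $(0,2,0)$ which is
not in $M_X$ either belongs to a $4$-dimensional family of stable sheaves
parametrized by the smooth conics of $X$, or has Jordan--H\"older factors
$\III_l,\III_{l'}$ for two lines $l,l'\subset X$.
\end{theorem}

The divisor $F+F$ will correspond to $\MMM^\partial$.

\begin{lemma}\label{lines}
Let $b\in U$, and let $(l,l')$ be a general pair of lines in $X=X_b$. There is a
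unique nonsplit extension
$$
0\lra\III_l\lra\GGG_{l,l'}\lra\III_{l'}\lra0 .
$$
The sheaf $\GGG=\GGG_{l,l'}$ is simple, $\Ext^2(\GGG,\GGG)=0$, and
$\GGG|_S\in\MMM^\partial$.
\end{lemma}

\begin{proof}
The lines are disjoint. They meet $S$ in points $p,q$ outside $\bigcup e_i$, since
the lines meeting a given line form a curve in $F$. The sheaf $\III_l$ has no
cohomology, and $\omega_X=\OOO_X(-2)$. Therefore
\begin{gather*}
\Ext^i(\III_{l'},\III_l)=\Ext^{i+1}(\OOO_{l'},\OOO_X)=H^{2-i}(\OOO_{l'}(-2))^*,\\
\Ext^2(\III_l,\III_l)=\Ext^3(\OOO_l,\III_l)=H^0(N_{l/X}(-2))^*=0 .
\end{gather*}
The first group is $\CC$ for $i=1$ and zero otherwise. This gives the existence and
uniqueness of $\GGG$, and the vanishing of $\Ext^2(\GGG,\GGG)$. A nonsplit extension
of two nonisomorphic stable sheaves with the same Hilbert polynomial is simple.

The extension class is a nonzero section of
$\mathcal Ext^1(\III_{l'},\III_l)=\det N_{l'/X}\simeq\OOO_{l'}$. It vanishes
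nowhere, so $\GGG$ is locally free along $l'$. The restriction $\GGG|_S$ is an
extension of $\III_q$ by $\III_p$. It is locally free at $q$, hence does not split.
\end{proof}

Let $\NNN$ be the space of pairs $(b,\GGG)$, where $b\in U$ and $\GGG$ is a simple
Gieseker semistable sheaf on $X_b$ of rank $2$ with Chern classes $(0,2,0)$, such
that $\Ext^2(\GGG,\GGG)=0$ and $\GGG|_S\in\MMM$. These conditions are open in the
relative moduli space of simple sheaves. We have $\Ext^3(\GGG,\GGG)=0$ and
$\chi(\GGG,\GGG)=-4$, so $\NNN$ is smooth over $U$ of relative dimension $5$. There
is a morphism
$$
\Phi:\NNN\lra T^*\MMM,\qquad(b,\GGG)\longmapsto(\GGG|_S,\varphi(\GGG)).
$$
Let $\NNN^s\subset\NNN$ be the open set where $\GGG\in M_{X_b}$. By Theorem
\ref{known} (i) and Proposition \ref{hdef}, $\Phi$ maps $\NNN^s$ bijectively onto
$h^{-1}(U)\subset T^*\MMM^s$, and
\begin{equation}\label{hphi}
h\circ\Phi(b,\GGG)=b\qquad\text{on }\NNN^s .
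\end{equation}
Both spaces are smooth of dimension $10$, so $\Phi|_{\NNN^s}$ is an open embedding.

For $b\in U$, we write $\NNN_b$ for the fiber of $\NNN$, $J_b$ for the variety $J$
of $X_b$, and $\gamma:\NNN_b\to J_b$ for the morphism given by the second Chern
class.

\begin{lemma}\label{big}
For general $b\in U$, there is an irreducible open subset
$\NNN_b^\circ\subset\NNN_b$, containing the general $\GGG_{l,l'}$, such that
$\gamma:\NNN_b^\circ\to J_b$ is \'etale and birational, and the complement of its
image has codimension at least $2$. Hence all regular functions and differential
forms on $\NNN_b^\circ$ come from $J_b$.
\end{lemma}

\begin{proof}
A pair $(b,\GGG)$ with $\GGG\in M_{X_b}$ corresponds to an $SL_6$-orbit of pairs
$(A,B)$. This orbit has dimension $35$, because $\GGG$ is simple. By Lemma
\ref{bad} (i), the pairs $(b,\GGG)$ with $\GGG|_S$ nonstable form a set of
dimension at most $7$. So for general $b$, the complement of $\NNN^s_b$ in
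$M_{X_b}=J_b\setminus(F+F)$ has dimension at most $2$.

Near $\GGG_{l,l'}$, the sheaves which are not in $M_{X_b}$ depend on at most $4$
parameters, by Theorem \ref{known} (iii) and Lemma \ref{lines}. So $\NNN^s_b$ is
dense there, and $\gamma$ is birational on the component of $\NNN_b$ containing
the $\GGG_{l,l'}$. These sheaves form a divisor in it, which dominates the divisor
$F+F$. A birational morphism of smooth spaces is \'etale at the general point of
a divisor which it does not contract. We take for $\NNN_b^\circ$ the locus where
$\gamma$ is \'etale in this component.
\end{proof}

\begin{proposition}\label{extend}
For general $b$, the map $\Phi$ is \'etale at all points of $\NNN_b^\circ$. The map
$h$ extends to a morphism $T^*\MMM\to\BB$, and hence defines a morphism
$h:T^*Y\to\BB$.
\end{proposition}

\begin{proof}
Let $\omega$ be the canonical symplectic form of $T^*\MMM$. Divide
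$\Phi^*\omega^5$ by a constant volume form on $\BB$, and restrict the result to
$\NNN_b^\circ$. We get a regular $5$-form, which is nonzero because $\Phi$ is
\'etale on $\NNN^s$. By Lemma \ref{big}, it is the pullback of a nonzero $5$-form
on the abelian variety $J_b$. So it vanishes nowhere, which is the first assertion.

In particular, $\Phi$ is a local isomorphism at a general point $\GGG_{l,l'}$. Its
image lies on the divisor $T^*\MMM|_{\MMM^\partial}$. By (\ref{hphi}), $h$ is
regular near this image. The divisor is irreducible, so $h$ has no pole along it.
The last assertion follows from Proposition \ref{model}.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be any smooth cubic surface.

(i) For general $b\in\BB$, the fiber of $h:T^*Y\to\BB$ over $b$ is isomorphic to
the complement of a closed subset of codimension at least $2$ in the intermediate
Jacobian of $X_b$.

(ii) The general fiber of $h$ is Lagrangian, and the components
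$\ell_0,\dots,\ell_3,c$ of $h$ Poisson commute.

(iii) The algebra $\bigoplus_mH^0(Y,S^mT_Y)$ is the polynomial ring on
$\ell_0,\dots,\ell_3\in H^0(S^2T_Y)$ and $c\in H^0(S^3T_Y)$.
\end{theorem}

\begin{proof}
(i) We conclude as in \cite[Sect.~5]{BEHLV}. The general fiber $Z_b=h^{-1}(b)$ is
smooth of pure dimension $5$, with trivial canonical bundle. The spaces $T^*Y$ and
$\NNN^s$ have isomorphic dense open subsets over $\BB$, and each component of the
general fiber meets this common open set. So $Z_b$ is irreducible and birational to
$J_b$. A rational map from a smooth variety to an abelian variety is regular, so we
obtain a birational morphism $j:Z_b\to J_b$.

The locus in $\NNN$ where $\GGG|_S\notin\MMM'$ has codimension at least $2$ in the
open set where $\Phi$ is \'etale. For general $b$ it therefore meets
$\NNN_b^\circ$ in codimension at least $2$, and we remove it from $\NNN_b^\circ$.
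Then $\Phi$ and $\rho'$ define a birational morphism $u:\NNN_b^\circ\to Z_b$ with
$j\circ u=\gamma$. By Lemma \ref{big}, the regular functions on $Z_b$ are constant.
The canonical bundles of $Z_b$ and $J_b$ are trivial, so the Jacobian determinant
of $j$ is a nonzero constant. Thus $j$ is \'etale and birational, hence an open
embedding. Its image contains $\gamma(\NNN_b^\circ)$.

(ii) By (i), the restriction of the Liouville $1$-form to $Z_b$ extends to $J_b$.
It is therefore closed, that is, $\omega|_{Z_b}=0$. It follows that the Poisson
brackets of the components of $h$ vanish on a dense open set.

(iii) The algebra in question is the ring of regular functions on $T^*Y$. The
components of $h$ are algebraically independent, because $h$ is dominant. By (i),
any regular function on $T^*Y$ is constant on the general fiber. So it has the form
$(P/Q)\circ h$, with coprime polynomials $P,Q$ on $\BB$. It is also regular on
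$T^*\MMM^s$, so $h(T^*\MMM^s)$ does not meet the set $\{Q=0,\ P\ne0\}$. By Lemma
\ref{bad} (ii), $Q$ is constant.
\end{proof}

\section{Comparison with Hitchin systems}

For a Hitchin system, the curve can be read off from the tangent hyperplanes to the
discriminant; see \cite{HR}. We examine these hyperplanes for
$\Delta=\BB\setminus U$.

\begin{lemma}\label{disc}
(i) $\Delta$ is the image of the finite map
$$
\CC^4\lra\BB,\qquad x\longmapsto(-df_x,\,2f(x)).
$$
It is an irreducible hypersurface. At the image of a general $x$, its conormal line
is spanned by the linear form $(\ell,c)\mapsto\ell(x)+c$.

(ii) $\Delta$ is the only irreducible hypersurface of $\BB$ around which the local
system $H^1(h^{-1}(b),\QQ)$ has nontrivial local monodromy. This monodromy has
infinite order.
\end{lemma}

\begin{proof}
(i) $X_b$ is smooth along $S$. A point $(x,1)$ is singular on $X_b$ if and only if
$df_x+\ell=0$ and $f(x)+\ell(x)+c=0$. By Euler's formula, this means that
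$b=(-df_x,2f(x))$. The map is finite, because the partial derivatives of $f$ vanish
simultaneously only at $0$. Euler's formula also gives
$\sum x_i\,d(\partial f/\partial x_i)=2\,df$. So $\sum x_i\,d\ell_i+dc$ pulls back
to zero on $\CC^4$, which identifies the conormal line.

(ii) By Theorem \ref{main} (i), the local system is that of the $H^3(X_b,\QQ)$, so
it extends over $U$. For general $b\in\Delta$, the conormal line determines $x$.
Hence $X_b$ has just one singular point. It is a node, since $x\mapsto df_x$ is
generically \'etale. Varying $c$ gives a smoothing with smooth total space. The
vanishing cycle of a cubic threefold with one node is nonzero in rational homology
\cite{CG}, and the Picard--Lefschetz formula applies.
\end{proof}

\begin{corollary}
The fibration $h$ is not isotrivial, and the variety $Y$ determines the surface $S$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{disc} (ii). The graded algebra of
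symmetric tensors determines $h$ and the subspace $\BB_2\subset\BB$, and the
monodromy determines $\Delta$. By Lemma \ref{disc} (i), $\Delta\cap\BB_2$ is the cone
over the dual surface of $S$. Now use biduality.
\end{proof}

Let $C$ be a smooth connected projective curve, and $\mathfrak g$ a reductive Lie
algebra with Cartan subalgebra $\mathfrak t$. Let $q_1,\dots,q_r$ be basic invariant
polynomials, of degrees $d_1,\dots,d_r$, each defined on the center or on one simple
factor. Choose finite-dimensional spaces $V_i$, possibly zero, of meromorphic
sections of $\omega_C^{\otimes d_i}$, and give $V_i$ the weight $d_i$. A point
$a=(a_i)\in\bigoplus V_i$ defines a \emph{cameral curve} $C_a$, namely the smooth
projective model of the reduced curve $\{q_i=a_i\}$ in the total space of
$\omega_C\otimes\mathfrak t$.

\begin{definition}\label{deftype}
A Lagrangian fibration on a cotangent bundle is \emph{of Hitchin type} if its base is
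$\CC^*$-equivariantly isomorphic to some $\bigoplus V_i$ as above, in such a way that
over a dense open set the local system $H^1(\text{fiber},\QQ)$ is a direct summand of
$H^1(C_a,\QQ)$.
\end{definition}

This covers the Hitchin systems of all reductive groups, the parabolic ones for
$SL_n$ and $GL_n$, and those with full flags for any group. It also covers the
variants in which the $V_i$ are cut out by invariance under a finite group acting on
$C$. The systems of \cite{KL} and \cite{BEHLV} are of Hitchin type, with $C=\PP^1$
and $\mathfrak g=\mathfrak{sl}_2$.

\begin{theorem}\label{nothitchin}
The fibration $h:T^*Y\to\BB$ is not of Hitchin type.
\end{theorem}

\begin{proof}
Assume that it is. The only weights of $\BB$ are $2$ and $3$, so the isomorphism
$\BB\simeq\bigoplus V_i$ is linear, and $V_i=0$ unless $d_i\in\{2,3\}$. A simple
factor of $\mathfrak g$ has one basic invariant $u_2$ of degree $2$ and at most one,
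$u_3$, of degree $3$. Thus the values of $a$ for this factor lie in a coordinate
subspace of dimension at most $2$ of its adjoint quotient. The reduced preimage of
this subspace in the Cartan subalgebra is \'etale over the complement of a proper
closed $\CC^*$-invariant subset. That subset is contained in the zeros of finitely
many polynomials of the form
$$
u_2,\qquad u_3,\qquad u_3^2-\kappa u_2^3\quad(\kappa\ne0).
$$
Let $P_1,\dots,P_m$ be the distinct polynomials obtained in this way from all the
factors; they involve only coordinates with $V_i\ne0$. Let $\Sigma\subset C$ be a
nonempty finite set containing all poles and base points of the nonzero $V_i$. Then
$C_a\to C$ is unramified outside $\Sigma$ and the zeros of the $P_k(a)$.

Let $a$ be a general point of $\Delta$. By Lemma \ref{disc} (ii), the family of
cameral curves is not topologically trivial near $a$. So one of the following two
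cases occurs.

(a) \emph{At some point of $\Sigma$, some $P_k(a)$ has higher order than it has for
a general point of $\BB$.} The generic leading coefficient of $P_k$ at that point is
a polynomial in the leading coefficients of $u_2$ and $u_3$, which are fixed linear
forms on $\BB_2$ and $\BB_3$. The hypersurface $\Delta$ is a component of its zero
set. So the conormal vectors of $\Delta$, restricted to $\BB_2$, lie on one line.

(b) \emph{The product $\prod P_k(a)$ is not identically zero and has a multiple zero
at a point $z\notin\Sigma$.} After shrinking to an analytic open subset of $\Delta$,
we may take $z$ to be a holomorphic function of $a$. Trivialize $\omega_C$ near $z$.
If only one $P_k$ vanishes at $a(z)$ and $dP_k\ne0$ there, then differentiating
$P_k(a(z))=0$ along $\Delta$ gives
$$
dP_k(\dot a(z))=0\qquad\text{for all }\dot a\in T_a\Delta,
$$
because the zero is multiple. Otherwise there are two polynomials $Q_1,Q_2$ vanishing
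at $a(z)$ with independent differentials: either the two coordinates $u_2,u_3$ of one
factor, or two of the $P_k$ belonging to different factors. Differentiate
$Q_1(a(z))=Q_2(a(z))=0$ along $\Delta$ and eliminate $\dot z$. We find a nontrivial
linear combination of $dQ_1$ and $dQ_2$ which kills $\dot a(z)$ for all
$\dot a\in T_a\Delta$.

Since $z\notin\Sigma$, the linear form on $\BB$ obtained in either way is nonzero, so
it spans the conormal line. Its restriction to $\BB_2$ is a combination of at most
two of the evaluation forms $a\mapsto a_i(z)$. As $z$ runs over $C$, such
combinations sweep out a finite union of cones of dimension at most $3$.

In both cases the restrictions to $\BB_2$ of the conormal vectors lie in a subset of
dimension at most $3$ of $\BB_2^*=\CC^4$. By Lemma \ref{disc} (i), they fill an open
subset. This is a contradiction.
\end{proof}

\section{Flat connection on the spaces of sections}

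Let $H$ be the pullback of the hyperplane class to $Y$, and $E_1,\dots,E_6$ the
exceptional divisors. Put $\Theta=3H-\sum E_i$, so that $K_Y=-2\Theta$. The cubic
hypersurface of singular conics contains each $\Pi_i$ and is smooth at its general
point. So $\Theta$ is the class of its strict transform.

\begin{lemma}\label{inj}
Let $L$ be a line bundle on $Y$ with $H^0(Y,L)\ne0$. Then contraction with the class
$\xi=c_1(L)-\frac12c_1(K_Y)\in H^1(Y,\Omega^1_Y)$ is an injective map
$H^0(Y,S^2T_Y)\to H^1(Y,T_Y)$.
\end{lemma}

\begin{proof}
We follow Hitchin's argument in \cite{H2}. Let $G\in H^0(S^2T_Y)$ be nonzero, and let
$v_G$ be its Hamiltonian vector field on $T^*Y$. View vector fields on $Y$ as
functions on $T^*Y$. Then the contraction of $G$ with $\xi$ becomes a class in
$H^1(T^*Y,\OOO)$. Up to a nonzero constant, it is the contraction of $v_G$ with the
pullback of $\xi$.

Restrict this class to a general fiber $Z_b\subset J_b$ of $h$. By Theorem
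\ref{main}, $v_G$ is tangent to $Z_b$ and extends to a nonzero constant vector field
on $J_b$. The class $\xi$ is that of $L(\Theta)$. The pullback of $L(\Theta)$ extends
to a line bundle on $J_b$, given by an effective divisor. This divisor contains
$F+F$, because the sheaves $\GGG_{l,l'}$ lie over singular conics. On an abelian
variety, the sum of an ample divisor and an effective one is ample. The contraction
of an ample class with a nonzero constant vector field is nonzero in $H^1(J_b,\OOO)$.
Finally, $H^1(J_b,\OOO)\to H^1(Z_b,\OOO)$ is injective, since $J_b\setminus Z_b$ has
codimension at least $2$.
\end{proof}

\begin{lemma}\label{h1}
We have $H^0(Y,T_Y)=0$ and $h^1(Y,T_Y)=4$. Hence the map of Lemma \ref{inj} is
bijective.
\end{lemma}

\begin{proof}
The vanishing is part of Theorem \ref{main} (iii), and Lemma \ref{inj} with
$L=\OOO_Y$ gives $h^1(T_Y)\ge4$. For the blowup $\sigma:\tilde P\to P$ of a smooth
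center with normal bundle $N$, we have $R\sigma_*T_{\tilde P}=\ker(T_P\to N)$. So
$h^1(T)-h^0(T)$ increases by at most $h^0(N)$. If $N_j$ is the normal bundle of the
$j$-th center, we obtain
\begin{equation}\label{count}
h^1(T_Y)\le-35+\sum_{j=1}^6h^0(N_j).
\end{equation}

Represent the $p_i$ by vectors of $W^*$. Then $\Pi_j=\PP(p_j\cdot W^*)$, and the
sections of its normal bundle in $\PP^5$ are the linear maps
$\psi:W^*\to S^2(W^*/p_j)$. They form a space of dimension $9$. Near
$\Pi_i\cap\Pi_j$, choose coordinates $(y_1,y_2,y_1',y_2',w)$ with $\Pi_i=\{y'=w=0\}$
and $\Pi_j=\{y=w=0\}$. On the blowup of $\Pi_i$, let $s$ be a local equation of the
exceptional divisor. The normal bundle of the strict transform of $\Pi_j$ is
generated by $\partial_{y_1},\partial_{y_2},s\,\partial_w$. So $H^0(N_j)$ consists of
the normal fields whose value at $\Pi_i\cap\Pi_j$ is tangent to $\Pi_i$ for all
$i<j$. These are the $\psi$ such that $p_i$ divides $\psi(p_i)$ in $S^2(W^*/p_j)$.

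We check that the five conditions with $i\ne j$ are independent. Choose coordinates
with $p_j=(0,0,1)$ and $p_i=(1,z_i,w_i)$. The $z_i$ are distinct, because no three of
the points are collinear. The conditions read
$$
\psi_0(z_i)+z_i\psi_1(z_i)+w_i\psi_2(z_i)=0,
$$
where $\psi_0,\psi_1,\psi_2$ are arbitrary polynomials of degree at most $2$. The
first two terms already give the hyperplane of $\CC^5$ formed by the values of cubic
polynomials. If the conditions were dependent, the vectors $(w_i)$, $(z_iw_i)$ and
$(z_i^2w_i)$ would all lie in this hyperplane. Then $w_i$ would be a polynomial of
degree at most $1$ in $z_i$, and five of the points would be collinear.

Thus $h^0(N_j)=10-j$, and (\ref{count}) gives $h^1(T_Y)\le-35+39=4$.
\end{proof}

We recall the general construction of heat operators, due to Welters and Hitchin, in
the form given in \cite[Sect.~2.3]{vGdJ} and \cite[Sect.~3]{BBMP}. Let
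$p:\YYY\to\TTT$ be a smooth projective morphism of smooth varieties, with connected
fibers satisfying $H^1(\OOO)=H^0(T)=0$. Let $\LLL$ be a line bundle on $\YYY$, and
$\kappa:T_\TTT\to R^1p_*T_{\YYY/\TTT}$ the Kodaira--Spencer map. The symbol sequence
of the relative differential operators on $\LLL$ of order at most $2$, taken modulo
functions, has a connecting map
$$
\mu_\LLL:p_*S^2T_{\YYY/\TTT}\lra R^1p_*T_{\YYY/\TTT}.
$$
Up to a nonzero constant, it is contraction with
$c_1(\LLL)-\frac12c_1(K_{\YYY/\TTT})$. Let $v$ be a vector field on an affine open
subset of $\TTT$, and suppose that $\mu_\LLL(G)=-\kappa(v)$. Then over this subset
there is a \emph{heat operator} $D_v$ on $\LLL$ with symbol $G$. This is a
differential operator which, in local coordinates, is the sum of $v$ and a second
order operator along the fibers with symbol $G$. It is unique up to adding a function
on $\TTT$.

Now let $\TTT\subset(\PP^2)^6$ be the open set of six distinct points, no three on a
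line and not all on a conic. Let $p:\YYY\to\TTT$ be the family of the varieties $Y$.

\begin{theorem}\label{connection}
Let $\LLL$ be any line bundle on $\YYY$ with $p_*\LLL\ne0$. Then $p_*\LLL$ is a vector
bundle with fibers $H^0(Y,\LLL|_Y)$. It carries a flat projective connection given by
heat operators, whose symbols are linear combinations of $\ell_0,\dots,\ell_3$.
\end{theorem}

\begin{proof}
By semicontinuity, $\LLL$ has a nonzero section on every fiber. The fibers are
rational and have no vector fields. By Theorem \ref{main} and Lemma \ref{h1}, the
source and the target of $\mu_\LLL$ are vector bundles of rank $4$ commuting with base
change, and $\mu_\LLL$ is an isomorphism. Hence every local vector field $v$ on $\TTT$
has a heat operator $D_v$, with symbol $-\mu_\LLL^{-1}\kappa(v)$.

Locally on $\TTT$, these operators define connections on all the coherent sheaves
$R^ip_*\LLL$. These sheaves are therefore locally free and commute with base change.
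The ambiguity in $D_v$ is a function on $\TTT$, so we obtain a global projective
connection on $p_*\LLL$.

Flatness follows as in \cite{H2}. Let $v,w$ be commuting local vector fields. Then
$[D_v,D_w]$ is an operator along the fibers, of order at most $3$. Its symbol of order
$3$ is the Poisson bracket of the two symbols, which is zero by Theorem \ref{main}.
Its symbol of order $2$ then lifts to a global operator, so it lies in
$\ker\mu_\LLL=0$. Its symbol of order $1$ is a vector field on the fibers, hence zero.
Thus $[D_v,D_w]$ is a function on $\TTT$.
\end{proof}

For $\LLL=\OOO(dH-\sum m_iE_i)$ with $m_i\ge0$, the fiber of $p_*\LLL$ is the space of
forms of degree $d$ on $\PP^5$ with multiplicity at least $m_i$ along $\Pi_i$. This is
the statement made in the introduction.

\begin{remark}
The variety $Y$ is not Fano. Indeed, $\Theta$ is trivial on the strict transform of
the exceptional plane over the point $\Pi_1\cap\Pi_2$. We do not know whether there
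is a smooth Fano variety whose cotangent bundle is an integrable system with the
properties (i), (ii) of Theorem \ref{main}, for some family of abelian varieties, and
is not of Hitchin type.
\end{remark}

\begin{remark}
Theorem \ref{connection} gives infinitely many projective representations of
$\pi_1(\TTT)$, in the way that the Knizhnik--Zamolodchikov connection does for points
on a line. We have not computed them.
\end{remark}

\end{document}
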